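\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\title{Ordinal partition relations at double successors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newtheorem{Theorem}{Theorem}
\newtheorem{Claim}[Theorem]{Claim}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Cor}[Theorem]{Corollary}
\newtheorem{prob}[Theorem]{Problem}
\newtheorem*{EHprob}{The Erd\H{o}s--Hajnal Problem}
\theoremstyle{definition}
\newtheorem{Def}[Theorem]{Definition}
\newcommand{\restrict}{\upharpoonright}
\newcommand{\ZFC}{\mathrm{ZFC}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\GCH}{\mathrm{GCH}}
\newcommand{\DI}{\mathrm{DI}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\Y}{\mathcal{Y}}
\DeclareMathOperator{\otp}{otp}
\DeclareMathOperator{\cf}{cf}
\DeclareMathOperator{\rt}{rt}
\begin{document}
\begin{abstract}
We prove in $\ZFC$ that $\omega_2\not\rightarrow(\omega_1^2+\omega)^2_2$.
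This gives a negative answer to the question of Erd\H{o}s and Hajnal whether
$\omega_2\rightarrow(\alpha)^2_2$ can hold for all $\alpha<\omega_2$.
The ordinal $\omega_1^2+\omega$ is optimal: extending a theorem of Foreman and
Hajnal, we show that $\CH$ and an $\omega_1$-dense ideal on $\omega_1$ give
$\omega_2\rightarrow(\omega_1^2+n)^2_2$ for every finite $n$.
Both results extend to higher cardinals. In particular, the
Baumgartner--Hajnal theorem fails at every double successor, and
$\kappa=\mu^+=2^\mu$ implies
$\kappa^+\not\rightarrow[\kappa^2+\mu]^2_\kappa$.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}
Sierpi\'nski's coloring \cite{Sierp} shows that a partition of the pairs of
$\omega_1$ into two classes need not have an uncountable homogeneous set.
Nevertheless, a strong form of Ramsey's theorem survives at $\omega_1$ when
homogeneous sets are measured by order type.
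\begin{Theorem}[Baumgartner and Hajnal \cite{BH}]\label{thm:BH}
$\omega_1\rightarrow(\alpha)^2_2$ for every $\alpha<\omega_1$.
\end{Theorem}
Todorcevic \cite{positive} showed that the proper forcing axiom improves this
to $\omega_1\rightarrow(\omega_1,\alpha)^2$. Raghavan and Todorcevic \cite{RT}
studied how much of the axiom is needed for the improvement. Their work belongs
to a program in which a strong combinatorial principle is assumed in the
background, and a given statement is then matched with the value of a cardinal
invariant.

At $\omega_2$ a more basic question comes first, namely whether any hypothesis
at all yields the analogue of Theorem \ref{thm:BH}. It goes back to the problem
lists of Erd\H{o}s and Hajnal; see \cite{EH}, \cite{FH} and \cite{HL}.
\begin{EHprob}
Is it consistent that $\omega_2\rightarrow(\alpha)^2_2$ for every
$\alpha<\omega_2$?
\end{EHprob}
By Sierpi\'nski's coloring, $\CH$ is necessary. It is sufficient for
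$\alpha<\omega_1+\omega$ (see \cite{BHT}), while
$\omega_2\not\rightarrow(\omega_1+\omega)^2_2$ holds in the constructible
universe \cite{Rebholz}. Longer homogeneous sets have come from saturated
ideals. Laver \cite{Laver} obtained the consistency of
$\omega_2\rightarrow(\omega_1\cdot2+1,\alpha)^2$ for all $\alpha<\omega_2$, and
the strongest earlier result known to us is the following.
\begin{Theorem}[Foreman and Hajnal \cite{FH}]\label{thm:FH}
Assume $\CH$ and that there is an $\omega_1$-dense ideal on $\omega_1$. Then
$\omega_2\rightarrow(\omega_1^2+1,\alpha)^2$ for every $\alpha<\omega_2$.
\end{Theorem}
Woodin proved that this hypothesis is consistent relative to an almost huge
cardinal (see \cite{Foreman}).

In this paper we solve the Erd\H{o}s--Hajnal Problem and find the exact ordinal
at which the positive results must stop.
\begin{Theorem}\label{thm:main}
\leavevmode
\begin{enumerate}
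\item $\omega_2\not\rightarrow(\omega_1^2+\omega)^2_2$.
\item If $\CH$ holds and there is an $\omega_1$-dense ideal on $\omega_1$, then
$\omega_2\rightarrow(\alpha)^2_2$ for every $\alpha<\omega_1^2+\omega$.
\end{enumerate}
\end{Theorem}
Part (1) is a theorem of $\ZFC$. Together with Sierpi\'nski's coloring, the two
parts give an equivalence of the kind sought in \cite{RT}.
\begin{Cor}
Assume that there is an $\omega_1$-dense ideal on $\omega_1$, and let
$\alpha\geq\omega_1$. Then $\omega_2\rightarrow(\alpha)^2_2$ holds if and only
if $2^{\aleph_0}=\omega_1$ and $\alpha<\omega_1^2+\omega$.
\end{Cor}

In Section \ref{sec:negative} we prove that
$\kappa^+\not\rightarrow(\kappa^2+\mu)^2_2$ whenever $\mu$ is an infinite
cardinal and $\kappa=\mu^+$. The coloring has two classical ingredients: the
diagonalization under $2^\mu=\mu^+$ of Erd\H{o}s, Hajnal and Rado \cite{EHR},
and Todorcevic's walks on ordinals \cite{pairs}. The new step is to use a
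rapidly increasing $\kappa^+$-sequence of functions to select a place in the
code of a walk at which the diagonalization can be applied.

In Section \ref{sec:positive} we prove that for regular $\mu$, a suitable dense
ideal on $\kappa$ gives $\kappa^+\rightarrow(\alpha)^2_2$ for all
$\alpha<\kappa^2+\mu$. We use an elementary submodel in the manner of
Baumgartner, Hajnal and Todorcevic \cite{BHT}. The use of density to reach
order type $\kappa^2$ is due to Foreman and Hajnal \cite{FH}, and the passage
beyond $\kappa^2+1$ is related to the unbalanced partition theorem of
\cite{BHT}. The proof does not assume any result from these papers.

\section{Notation}\label{sec:notation}
Throughout, $\mu$ is an infinite cardinal and $\kappa=\mu^+$. The expressions
$\kappa^2+\mu$, $\mu\cdot\omega$ and $\kappa^m$ (for $m<\omega$) refer to
ordinal arithmetic, while $2^\mu$ and $\kappa^\mu$ are cardinal powers. The
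symbol $\subset$ allows equality.

For a coloring $c$ of pairs of ordinals and $a<y$, we write $c(a,y)$ for
$c(\{a,y\})$. A set is \emph{$i$-homogeneous} if all its pairs have color $i$.
The relation $\lambda\rightarrow(\alpha,\beta)^2$ says that every
$c:[\lambda]^2\rightarrow2$ has a $0$-homogeneous set of order type $\alpha$ or
a $1$-homogeneous set of order type $\beta$. When $\alpha=\beta$ it is written
$\lambda\rightarrow(\alpha)^2_2$. The relation
$\lambda\not\rightarrow[\alpha]^2_\kappa$ says that some
$c:[\lambda]^2\rightarrow\kappa$ takes all $\kappa$ values on the pairs of
every set of order type $\alpha$.

All ideals are proper. Let $J$ be an ideal on a set $B$. An arbitrary set $X$
is \emph{$J$-null} if $X\cap B\in J$, and \emph{$J$-positive} otherwise.
``Almost all'' means all outside a null set, and $X\subset_J Y$ means that
$X\setminus Y$ is null. The \emph{restriction} of $J$ to a positive set $W$ is
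$J\restrict W=\{X\subset B:X\cap W\in J\}$. A family $\D$ of positive subsets
of $B$ is \emph{dense} if for every positive $X$ there is $W\in\D$ with
$W\subset_J X$. We call $J$ \emph{$\kappa$-dense} if it is $\kappa$-complete,
contains all singletons, and has a dense family of size at most $\kappa$.

Suppose that $I$ is an ideal on $P$ and that $J_p$, for $p\in P$, are ideals on
pairwise disjoint sets $B_p$. Their \emph{$I$-sum} is the ideal of all
$X\subset\bigcup_{p\in P}B_p$ that are $J_p$-null for $I$-almost all $p$.

\section{A negative partition relation at double successors}\label{sec:negative}
The main result of this section is a square bracket relation.
\begin{Theorem}\label{thm:negative}
If $2^\mu=\kappa$, then $\kappa^+\not\rightarrow[\kappa^2+\mu]^2_\kappa$.
\end{Theorem}
\begin{Cor}\label{cor:negative}
$\kappa^+\not\rightarrow(\kappa^2+\mu)^2_2$.
\end{Cor}
\begin{proof}[Proof (assuming Theorem \ref{thm:negative})]
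If $2^\mu=\kappa$, take the coloring of Theorem \ref{thm:negative} and identify
all non-zero colors. If $2^\mu\geq\kappa^+$, use the Sierpi\'nski--Kurepa
theorem $2^\mu\not\rightarrow(\mu^+)^2_2$ (see \cite{HL}).
\end{proof}
The case $\mu=\omega$ is Theorem \ref{thm:main}(1).

We begin the proof of Theorem \ref{thm:negative} with some standard facts about
walks. For $0<z<\kappa^+$ fix $C_z\subset z$ of order type at most $\kappa$
such that $C_z\setminus a\neq\emptyset$ for every $a<z$. Then
$\otp(C_z\cap a)<\kappa$ for every $a<z$.
\begin{Def}
For $a\leq z<\kappa^+$, let $z=\beta_0>\beta_1>\dots>\beta_n=a$ be given by
$\beta_{l+1}=\min(C_{\beta_l}\setminus a)$. Put
\[
 s(a,z)=\{\otp(C_{\beta_l}\cap a):l<n\}.
\]
This is a finite subset of $\kappa$, and $s(a,a)=\emptyset$.
\end{Def}
\begin{Lemma}\label{lem:walks}
Let $z<\kappa^+$.
\begin{enumerate}
\item For every $y\leq z$ there is $\nu<\kappa$ such that
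$s(a,y)\setminus\nu=s(a,z)\setminus\nu$ for all $a\leq y$.
\item For every $\nu<\kappa$, the set $\{a\leq z:s(a,z)\subset\nu\}$ has size
at most $\mu$.
\item If $\delta\leq z$ and $\cf(\delta)=\kappa$, then
$s(\delta,z)\subset s(a,z)$ for all sufficiently large $a<\delta$.
\end{enumerate}
\end{Lemma}
\begin{proof}
We prove (1) by induction on $z$, and may assume $y<z$. The set
$F=(C_z\cap y)\cup\{\min(C_z\setminus y)\}$ has size at most $\mu$. By the
inductive hypothesis there is $\nu<\kappa$, larger than $\otp(C_z\cap y)$, such
that $s(a,\beta)\setminus\nu=s(a,y)\setminus\nu$ whenever $\beta\in F$ and
$a\leq\min\{\beta,y\}$. If $a\leq y$, then $\beta=\min(C_z\setminus a)$ belongs
to $F$, and $s(a,z)=\{\otp(C_z\cap a)\}\cup s(a,\beta)$. So $\nu$ works.

For (2), note that $\beta_l$ and $\otp(C_{\beta_l}\cap a)$ determine
$\beta_{l+1}$. Hence each $a$ in the given set is determined by a finite
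sequence of ordinals below $\nu$.

For (3), let $z=\beta_0>\dots>\beta_n=\delta$ be the walk from $z$ to $\delta$.
For $l<n$ the set $C_{\beta_l}\cap\delta$ has size at most $\mu$, so it is
bounded in $\delta$. If $a<\delta$ is above all these sets, then
$C_{\beta_l}\cap a=C_{\beta_l}\cap\delta$ for $l<n$, and the walk from $z$ to
$a$ begins with $\beta_0,\dots,\beta_n$.
\end{proof}

For the rest of the section assume $2^\mu=\kappa$. Then $\kappa^\mu=\kappa$,
and we fix an enumeration $\langle E_\eta:\eta<\kappa\rangle$ of the subsets of
$\kappa$ of cardinality $\mu$.
\begin{Lemma}\label{lem:h}
There are functions $h_j:\kappa\rightarrow\kappa$, for $j<\kappa$, such that
$\tau\in h_j''E_\eta$ whenever $\eta,\tau<j$.
\end{Lemma}
\begin{proof}
Fix $j$. There are at most $\mu$ pairs $(\eta,\tau)\in j\times j$, so we can
choose pairwise distinct points $x_{\eta,\tau}\in E_\eta$. Let
$h_j(x_{\eta,\tau})=\tau$, and let $h_j$ be $0$ elsewhere.
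\end{proof}
\begin{Lemma}\label{lem:f}
There are functions $f_z:\kappa\rightarrow\kappa$, for $z<\kappa^+$, with the
following properties.
\begin{enumerate}
\item If $y<z$, then $f_y(i)<f_z(i)$ for all sufficiently large $i<\kappa$.
\item If $X\subset z$ has cardinality $\mu$, then for all sufficiently large
$i<\kappa$ there is $\eta<f_z(i)$ with $\{f_y(i):y\in X\}=E_\eta$.
\end{enumerate}
\end{Lemma}
\begin{proof}
Suppose $f_y$ has been defined for $y<z$. Let $X\subset z$ have cardinality
$\mu$. By (1), the set $\{f_y(i):y\in X\}$ has cardinality $\mu$ for all
sufficiently large $i$. For such $i$ let $g_X(i)$ be an index of this set in
our enumeration, and let $g_X(i)=0$ for the other $i$. There are at most
$\kappa$ functions of the form $f_y$ or $g_X$. As $\kappa$ is regular, some
$f_z$ is eventually larger than each of them.
\end{proof}
\begin{Def}
Let $t$ be a finite subset of $\kappa$ and let $z<\kappa^+$. A \emph{$z$-gap of
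$t$} is a pair $(i,j)$ of consecutive elements $i<j$ of $t$ with
$f_z(i)\leq j$. For $a<z<\kappa^+$ put
\[
 c(a,z)=h_j(f_z(i)),\quad\text{where $(i,j)$ is the last $z$-gap of $s(a,z)$.}
\]
If $s(a,z)$ has no $z$-gap, put $c(a,z)=0$.
\end{Def}
\begin{proof}[Proof of Theorem \ref{thm:negative}]
Say that $\nu<\kappa$ \emph{settles} a set $X\subset\kappa^+$ if for all $y<z$
in $X$,
\[
 \forall a\leq y\,[s(a,y)\setminus\nu=s(a,z)\setminus\nu]
 \quad\text{and}\quad
 \forall i\geq\nu\,[f_y(i)<f_z(i)].
\]
By Lemmas \ref{lem:walks}(1) and \ref{lem:f}(1), a set of size $\mu$ is settled
by all sufficiently large $\nu<\kappa$.

Let $A,Z\subset\kappa^+$ have order types $\kappa^2$ and $\mu$ respectively,
with $A$ entirely below $z_0=\min Z$. Fix $\tau<\kappa$. We must find a pair
from $A\cup Z$ of color $\tau$.

Choose $\nu>\tau$ that settles $Z$. Divide $A$ into $\kappa$ consecutive blocks
of order type $\kappa$. Their suprema are distinct, so by Lemma
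\ref{lem:walks}(2) there is a block $R$ whose supremum $\delta$ satisfies
$s(\delta,z_0)\not\subset\nu$. By Lemma \ref{lem:walks}(2), (3) and the
$\Delta$-system lemma, there is $R'\subset R$ of size $\kappa$ such that the
sets $s(a,z_0)$, for $a\in R'$, are distinct and form a $\Delta$-system whose
root $r$ includes $s(\delta,z_0)$. Put $i_0=\max r$. Then $i_0\geq\nu$, so
$z\mapsto f_z(i_0)$ is one-to-one on $Z$. Fix $\eta_0$ with
\[
 E_{\eta_0}=\{f_z(i_0):z\in Z\}.
\]

Next choose $Y\subset A$ of order type $\mu\cdot\omega$ lying above $R$. Let
$Y_0,Y_1,\dots$ be its consecutive blocks of order type $\mu$, and put
$y_n=\min Y_{n+1}$. Choose $\nu'<\kappa$ so large that
\begin{enumerate}
\item[(a)] $\nu'$ is larger than $i_0$, $\eta_0$ and every element of
$E_{\eta_0}$;
\item[(b)] $\nu'$ settles $Y\cup Z$;
\item[(c)] for all $n<\omega$ and $i\geq\nu'$ there is $\eta<f_{y_n}(i)$ with
$\{f_y(i):y\in Y_n\}=E_\eta$.
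\end{enumerate}
The sets $s(a,z_0)\setminus r$, for $a\in R'$, are distinct and pairwise
disjoint. So we can fix $a\in R'$ for which $t=s(a,z_0)\setminus r$ is
non-empty and $\min t\geq\nu'$. By (a) and (b),
\[
 s(a,y)\setminus\nu'=t\quad\text{for all } y\in Y\cup Z.
\]
By (b) again, if $y<y'$ are in $Y\cup Z$, then every $y'$-gap of $t$ is a
$y$-gap of $t$.

Case I: $t$ has no $z_0$-gap. Put $j=\min t$, and let $z\in Z$. Then $t$ has no
$z$-gap. Since $\nu$ settles $Z$ and $\nu\leq i_0$, we have
$s(a,z)\setminus i_0=\{i_0\}\cup t$. By (a), $f_z(i_0)<j$. Hence $(i_0,j)$ is
the last $z$-gap of $s(a,z)$. It follows that
\[
 \{c(a,z):z\in Z\}=h_j''E_{\eta_0}.
\]
As $\eta_0,\tau<j$, this set contains $\tau$.

Case II: $t$ has a $z_0$-gap. Then for every $y\in Y$ the set of $y$-gaps of
$t$ is finite and non-empty, and it can only shrink as $y$ increases. So there
is $n$ such that this set is the same for all $y\in\bigcup_{l\geq n}Y_l$. Let
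$(i,j)$ be its last member. For each such $y$, the set $t$ is a final segment
of $s(a,y)$, so $(i,j)$ is the last $y$-gap of $s(a,y)$. In particular
$f_{y_n}(i)\leq j$. By (c) there is $\eta<j$ with
$\{f_y(i):y\in Y_n\}=E_\eta$. Therefore
\[
 \{c(a,y):y\in Y_n\}=h_j''E_\eta,
\]
and this set contains $\tau$.
\end{proof}

\section{Dense ideals and positive partition relations}\label{sec:positive}
We now show that the ordinal in Corollary \ref{cor:negative} cannot be lowered.
In this section $\mu$ is regular.
\begin{Def}
An ideal $J$ is \emph{good} if it is $\kappa$-complete and has a dense family
$\D$ such that every $\subset_J$-decreasing sequence in $\D$ of length less
than $\mu$ has a $\subset_J$-lower bound in $\D$. We write $\DI(\mu)$ for the
statement that $2^\mu=\kappa$ and there is a good $\kappa$-dense ideal on
$\kappa$.
\end{Def}
When $\mu=\omega$, every $\kappa$-complete ideal is good. So $\DI(\omega)$ is
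just the hypothesis of Theorem \ref{thm:FH}. In general $\DI(\mu)$ holds if
$2^\mu=\kappa$ and there is a normal ideal on $\kappa$ whose quotient algebra
has a dense subset isomorphic to $\mathrm{Col}(\mu,\kappa)$. Eskew and Hayut
\cite{EskewHayut} obtain from a huge cardinal a model of $\GCH$ with such an
ideal for every regular $\mu$.
\begin{Theorem}\label{thm:positive}
Assume $\DI(\mu)$. Then $\kappa^+\rightarrow(\kappa^2+\xi,\kappa^n)^2$ for all
$\xi<\mu$ and $n<\omega$.
\end{Theorem}
\begin{Cor}\label{cor:exact}
Assume $\DI(\mu)$. Then $\kappa^+\rightarrow(\alpha)^2_2$ if and only if
$\alpha<\kappa^2+\mu$.
\end{Cor}
\begin{proof}[Proof (assuming Theorem \ref{thm:positive})]
Combine the case $n=3$ of Theorem \ref{thm:positive} with Corollary
\ref{cor:negative}.
\end{proof}
The case $\mu=\omega$ gives Theorem \ref{thm:main}(2).

For the proof of Theorem \ref{thm:positive}, assume $\DI(\mu)$ and fix a good
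$\kappa$-dense ideal $I^*$ on $\kappa$. Fix also
$c:[\kappa^+]^2\rightarrow2$, and put $K(y)=\{a<y:c(a,y)=0\}$.
\begin{Lemma}\label{lem:good}
Restrictions of good ideals are good, and restrictions of $\kappa$-dense ideals
are $\kappa$-dense. If $I$ and all the $J_p$ are good, then so is the $I$-sum
of the $J_p$.
\end{Lemma}
\begin{proof}
Both operations preserve $\kappa$-completeness. For $J\restrict W$, keep those
members $X$ of the dense family that satisfy $X\subset_J W$.

For the sum $J$, let $\D$ and $\D_p$ witness that $I$ and $J_p$ are good. The
sets $\bigcup_{p\in P}W_p$ with $P\in\D$ and $W_p\in\D_p$ form a dense family.
Consider a $\subset_J$-decreasing sequence
$\langle\bigcup_{p\in P^\gamma}W^\gamma_p:\gamma<\lambda\rangle$ of such sets,
where $\lambda<\mu$. The $P^\gamma$ are $\subset_I$-decreasing, so they have a
lower bound $P\in\D$. By $\kappa$-completeness, almost every $p\in P$ belongs
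to all the $P^\gamma$ and is such that
$\langle W_p^\gamma:\gamma<\lambda\rangle$ is $\subset_{J_p}$-decreasing. For
these $p$ let $W_p\in\D_p$ be a lower bound, and for the other $p\in P$ let
$W_p\in\D_p$ be arbitrary. Then $\bigcup_{p\in P}W_p$ is a lower bound of the
sequence.
\end{proof}

The homogeneous sets will be extracted from trees of finite height whose nodes
carry ideals.
\begin{Def}
Let $1\leq m<\omega$. An \emph{$m$-tree} is a set $T\subset\kappa^+$, arranged
as a rooted tree with all leaves at distance $m$ from the root, together with
ideals $I_p$ for the non-leaf nodes $p$, such that
\begin{enumerate}
\item every child of $p$ is smaller than $p$ as an ordinal;
\item if $q<r$ are children of the same node, then $q$ is smaller than every
descendant of $r$;
\item $I_p$ is a good ideal on the set of children of $p$, containing all
singletons.
\end{enumerate}
The root is denoted $\rt(T)$, and $T_q$ is the subtree with root $q$. Leaves
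have \emph{height} $0$, their parents have height $1$, and so on. For
$q,r\in T$, we write $q\vee r$ for the node $p$ of least height with
$q,r\in T_p$.
\end{Def}
The symbol $<$ always refers to the order of the ordinals. Note that
$|T|\leq\kappa$. For $q\in T$ define an ideal $J_q$ on the leaves of $T_q$ as
follows. If $q$ is a leaf, then $J_q=\{\emptyset\}$. Otherwise $J_q$ is the
$I_q$-sum of the ideals $J_{q'}$, where $q'$ ranges over the children of $q$.
By Lemma \ref{lem:good}, every $J_q$ is good. For $i<2$ put
\[
 G_i^T(q)=\{y<\kappa^+:y>q\text{ and }c(a,y)=i\text{ for $J_q$-almost all }a\},
\]
and write $G_i(T)$ for $G_i^T(\rt(T))$. If $q$ is not a leaf and $y>q$, then
$y\in G_i^T(q)$ if and only if $y\in G_i^T(q')$ for almost all children $q'$ of
$q$.
\begin{Def}
A set $Y\subset\kappa^+$ is \emph{reflected at} a non-leaf node $p$ if either
$p\notin Y$ or almost all children of $p$ belong to $Y$. A tree \emph{reflects}
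a family $\Y$ if every member of $\Y$ is reflected at every non-leaf node.

Let $i<2$. A tree $T$ is \emph{$i$-linked} if there are sets
$L(p,q)\subset\kappa^+\setminus(q+1)$, defined for all nodes $p$ of height at
least $2$ and all $q\in T_p\setminus\{p\}$, such that the following hold.
\begin{enumerate}
\item[(L1)] Let $y\in L(p,q)$. If $q$ is a leaf, then $c(q,y)=i$. Otherwise
$y\in L(p,q')$ for almost all children $q'$ of $q$.
\item[(L2)] If $q$ is a child of $p$, then $p\in L(p,q)$.
\item[(L3)] $L(p,q)$ is reflected at every non-leaf node $r>q$ with
$q\vee r=p$.
\end{enumerate}
\end{Def}
Every $1$-tree is trivially $i$-linked. Reflecting $\Y$ and being $i$-linked
are both preserved when the ideals $I_p$ are enlarged.

We enlarge ideals in the following way. Let $W$ be $J_{\rt(T)}$-positive. At
each non-leaf node $p$ for which $W$ is $J_p$-positive, restrict $I_p$ to the
set of those children $q$ for which $W$ is $J_q$-positive. Call the resulting
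tree $T\restrict W$. By induction on height, the complement of $W$ is null for
the new ideal $J_p$ at every such $p$. Consequently,
\begin{equation}\label{eq:restrict}
 \text{if $y>\rt(T)$ and $c(a,y)=i$ for almost all $a\in W$, then }
 y\in G_i(T\restrict W).
\end{equation}
\begin{Lemma}\label{lem:extract}
Let $T$ be an $i$-linked $m$-tree. There is $S\subset T$, containing the root
and closed under taking parents, such that every non-leaf node of $S$ has
$\kappa$ children in $S$, and $c(a,b)=i$ whenever $a<b$ are leaves of $T$ that
lie in $S$ and have different parents. In particular, there is an
$i$-homogeneous set of order type $\kappa^{m-1}$.
\end{Lemma}
\begin{proof}
Consider sets $S\subset T$ that contain the root, are closed under taking
parents, and satisfy
\begin{equation}\label{eq:inv}
 r\in L(q\vee r,q)\quad\text{whenever $q<r$ are in $S$ and $q\vee r$ has height
 at least $2$.}
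\end{equation}
Suppose that $S$ is such a set, $|S|<\kappa$, and $u\in S$ is not a leaf of
$T$. We check that $S\cup\{v\}$ satisfies \eqref{eq:inv} for almost all
children $v$ of $u$. Almost all $v$ lie outside $S$, and for these
$v\vee w=u\vee w$ for every $w\in S$. By $\kappa$-completeness, it suffices to
fix $w\in S$ such that $p=u\vee w$ has height at least $2$, and to verify
\eqref{eq:inv} for the pair $\{v,w\}$ for almost all $v$.

If $w<u$, then $u\in L(p,w)$ by \eqref{eq:inv}. By (L3), almost all $v$ belong
to $L(p,w)$, and in particular are larger than $w$. If $w=u$, then $p=u$, and
$w\in L(p,v)$ by (L2). If $w>u$, then $w\in L(p,u)$ by \eqref{eq:inv}, and so
$w\in L(p,v)$ for almost all $v$ by (L1).

Starting from $\{\rt(T)\}$, add one node at a time for $\kappa$ steps, taking
unions at limits. By bookkeeping we arrange that every non-leaf node that is
added, as well as the root, receives $\kappa$ children. The assertion about
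colors follows from \eqref{eq:inv} and (L1). Finally, the nodes of height $1$
in $S$ have order type at least $\kappa^{m-1}$. Choosing one child in $S$ of
each of them gives an $i$-homogeneous set of the same order type.
\end{proof}

Let $\theta$ be a sufficiently large regular cardinal. Since
$\kappa^\mu=\kappa$, there is $N\prec H(\theta)$ of size $\kappa$, closed under
sequences of length less than $\kappa$, with $\kappa\cup\{c,I^*\}\subset N$.
Then $\delta=N\cap\kappa^+$ is an ordinal, and every element of $N$ of size at
most $\kappa$ is a subset of $N$. Put
\[
 \U=\{Y\in N:Y\subset\kappa^+\text{ and }\delta\in Y\}.
\]
This family is closed under intersections of fewer than $\kappa$ sets. By
elementarity its members are unbounded in $\kappa^+$. Enumerate it as
$\langle Z_\zeta:\zeta<\kappa\rangle$.
\begin{Def}
A \emph{requirement} is a pair $(Y,\Y)$, where $Y\in\U$ and $\Y\in N$ is a
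family of at most $\kappa$ subsets of $\kappa^+$. A tree $T$ \emph{meets}
$(Y,\Y)$ if $T\subset Y$ and $T$ reflects $\Y$.

A family $\A\in N$ of trees is \emph{abundant} if every requirement is met by a
member of $\A$. By elementarity, such a member can then be found in $N$. The
family is \emph{$i$-abundant} if every requirement is met by some
$T\in\A\cap N$ with $\delta\in G_i(T)$.
\end{Def}
\begin{Lemma}\label{lem:step}
Let $\A$ be an $i$-abundant family of $i$-linked $m$-trees. Then every
requirement is met by an $i$-linked $(m+1)$-tree with root $\delta$ whose
subtrees at the children of $\delta$ form an increasing sequence
$\langle T^\eta:\eta<\kappa\rangle$ of members of $\A$, with
$T^\eta\subset Z_\zeta$ whenever $\zeta\leq\eta$.
\end{Lemma}
\begin{proof}
Let $(Y,\Y)$ be a requirement. We choose $T^\eta\in\A\cap N$ with
$\delta\in G_i(T^\eta)$ by recursion on $\eta<\kappa$. At stage $\eta$ the
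sequence $\langle T^\zeta:\zeta<\eta\rangle$ belongs to $N$. Hence
\begin{align*}
 Y_\eta&=\Big\{y\in Y\cap\bigcap_{\zeta\leq\eta}Z_\zeta:
 \forall\zeta<\eta\,[\rt(T^\zeta)<y]\Big\},\\
 \Y_\eta&=\Y\cup\{G_i^{T^\zeta}(q):\zeta<\eta\text{ and }q\in T^\zeta\}
\end{align*}
form a requirement, and we let $T^\eta$ meet it. Each $T^\eta$ is a subset of
$\delta$. Make the roots of the $T^\eta$ the children of $\delta$, and let
$I_\delta$ be the copy of $I^*$ under $\eta\mapsto\rt(T^\eta)$.

Every subset of $\kappa^+$ that belongs to $N$ is reflected at $\delta$,
because if it contains $\delta$ then it is some $Z_\zeta$. So the new tree
meets $(Y,\Y)$.

To see that it is $i$-linked, keep the sets $L(p,q)$ of each $T^\zeta$, and put
$L(\delta,q)=G_i^{T^\zeta}(q)$ for $q\in T^\zeta$. Conditions (L1) and (L2) are
immediate. For (L3), let $q\in T^\zeta$, and let $r>q$ be a non-leaf node with
$q\vee r=\delta$. If $r=\delta$, then $L(\delta,q)$ is reflected at $r$ because
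it belongs to $N$. Otherwise $r\in T^\eta$ for some $\eta>\zeta$, and
$L(\delta,q)$ is reflected at $r$ because it belongs to $\Y_\eta$.
\end{proof}
\begin{Def}
A \emph{row} is a $1$-tree whose ideal is $\kappa$-dense and whose leaves form
a $0$-homogeneous set of order type $\kappa$. A \emph{slab} is a $1$-tree whose
leaves form a $0$-homogeneous set, and in which every positive set of leaves
has order type $\kappa^2$.
\end{Def}
Both notions are preserved by restricting the ideal.
\begin{proof}[Proof of Theorem \ref{thm:positive}]
Fix $\xi<\mu$ and $n<\omega$, and suppose that there is no $0$-homogeneous set
of order type $\kappa^2+\xi$. We look for a $1$-homogeneous set of order type
$\kappa^n$.

If some $Y\in\U$ is disjoint from $K(\delta)$, then
$\{y\in Y:K(y)\cap Y=\emptyset\}$ belongs to $\U$. This set is $1$-homogeneous
and has size $\kappa^+$. So we may assume that
\begin{equation}\label{eq:meets}
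 K(\delta)\cap Y\neq\emptyset\quad\text{for every }Y\in\U.
\end{equation}
By Lemma \ref{lem:extract}, it suffices to find a $1$-linked $m$-tree for every
$m\geq1$.
\begin{Claim}\label{cl:rows}
The family of rows is abundant.
\end{Claim}
\begin{proof}
Let $(Y,\Y)$ be a requirement. Using \eqref{eq:meets}, choose
$b_\eta\in K(\delta)$ for $\eta<\kappa$ by recursion so that
\[
 b_\eta\in Y\cap\bigcap_{\zeta\leq\eta}Z_\zeta\cap
 \bigcap_{\zeta<\eta}\{y:b_\zeta\in K(y)\}.
\]
This is possible because the set on the right belongs to $\U$. Take the
$b_\eta$ as leaves, $\delta$ as the root, and a copy of $I^*$ as the ideal.
This row is contained in $Y$ and reflects every subset of $\kappa^+$ in $N$.
\end{proof}

Case I: the family of rows is not $0$-abundant. Let the requirement
$(Y^*,\Y^*)$ witness this. We first observe that $\delta\in G_1(R)$ for every
row $R\in N$ that meets $(Y^*,\Y^*)$. Otherwise $K(\delta)$ is positive for the
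ideal $J$ of $R$. This ideal has a dense family of size at most $\kappa$ that
belongs to $N$, and hence is a subset of $N$. So there is a positive $W\in N$
with $W\subset_J K(\delta)$. Then $R\restrict W$ is a row in $N$ that meets
$(Y^*,\Y^*)$, and $\delta\in G_0(R\restrict W)$ by \eqref{eq:restrict}. This
contradicts the choice of $(Y^*,\Y^*)$.

Let $\A_m$ be the family of $1$-linked $m$-trees $T$ such that $T_p$ is a row
for every node $p$ of height $1$. By Claim \ref{cl:rows}, $\A_1$ is abundant.
Suppose that $\A_m$ is abundant. Given a requirement $(Y,\Y)$, choose
$T\in\A_m\cap N$ that meets $(Y\cap Y^*,\Y\cup\Y^*)$. Each of its rows $T_p$
belongs to $N$ and meets $(Y^*,\Y^*)$, so $\delta\in G_1^T(p)$. It follows that
$\delta\in G_1(T)$. Thus $\A_m$ is $1$-abundant, and $\A_{m+1}$ is abundant by
Lemma \ref{lem:step}. By induction every $\A_m$ is non-empty, which completes
Case I.

Case II: the family of rows is $0$-abundant.
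\begin{Claim}\label{cl:slabs}
The family of slabs is abundant.
\end{Claim}
\begin{proof}
Given a requirement $(Y,\Y)$, apply Lemma \ref{lem:step} to the family of rows
with $i=0$. Then apply Lemma \ref{lem:extract} to the resulting $0$-linked
$2$-tree, and let $B$ be the set of leaves in $S$. Two elements of $B$ from the
same row have color $0$ by the definition of a row, and two from different rows
have color $0$ by Lemma \ref{lem:extract}. So $B$ is $0$-homogeneous.

Moreover, $B$ is the union of an increasing sequence
$\langle B_\eta:\eta<\kappa\rangle$ of sets of order type $\kappa$, and every
member of $\U$ includes all but fewer than $\kappa$ of the $B_\eta$. Put a copy
of $I^*$ on each $B_\eta$, and let $J$ be the $I^*$-sum of these copies. Then
$J$ is good, and its positive subsets of $B$ have order type $\kappa^2$. The
$1$-tree with root $\delta$, leaves $B$ and ideal $J$ is a slab. It is
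contained in $Y$ and reflects every subset of $\kappa^+$ in $N$.
\end{proof}
Now let $\A_m$ be the family of $1$-linked $m$-trees $T$ such that $T_p$ is a
slab for every node $p$ of height $1$.
\begin{Claim}\label{cl:null}
Let $T\in\A_m\cap N$ and $J=J_{\rt(T)}$. There is a $J$-positive $W\in N$ such
that $W\cap K(\delta)$ is $J$-null.
\end{Claim}
\begin{proof}
Suppose not. Let $\D\in N$ witness that $J$ is good. We choose, for
$\gamma<\xi$, ordinals $y_\gamma\in K(\delta)$ and sets $W_\gamma\in\D\cap N$
such that
\begin{enumerate}
\item[(a)] the $y_\gamma$ are increasing, lie above $\rt(T)$, and form a
$0$-homogeneous set;
\item[(b)] the $W_\gamma$ are $\subset_J$-decreasing, and
$W_\gamma\subset_J K(y_\gamma)$.
\end{enumerate}
At stage $\gamma$ the sequence of earlier choices belongs to $N$. So the
earlier sets have a lower bound $W\in\D\cap N$. The set
\[
 Y=\{y>\rt(T):W\cap K(y)\text{ is $J$-positive and }
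 \forall\gamma'<\gamma\,[y_{\gamma'}\in K(y)]\}
\]
belongs to $N$, and it contains $\delta$ by our supposition. By
\eqref{eq:meets}, choose $y_\gamma\in Y\cap K(\delta)$. Then $y_\gamma\in N$,
so there is $W_\gamma\in\D\cap N$ with $W_\gamma\subset_J W\cap K(y_\gamma)$.

As $\xi<\mu$, the whole sequence $\langle W_\gamma:\gamma<\xi\rangle$ has a
positive lower bound. By $\kappa$-completeness, the set $X$ of leaves of $T$
that belong to $K(y_\gamma)$ for all $\gamma<\xi$ is $J$-positive. Hence $X$ is
$J_p$-positive for some node $p$ of height $1$. Since $T_p$ is a slab,
$(X\cap T_p)\cup\{y_\gamma:\gamma<\xi\}$ is a $0$-homogeneous set of order type
$\kappa^2+\xi$. This is a contradiction.
\end{proof}
By Claim \ref{cl:slabs}, $\A_1$ is abundant. Suppose that $\A_m$ is abundant.
Given a requirement, choose $T\in\A_m\cap N$ that meets it, and take $W$ as in
Claim \ref{cl:null}. Then $T\restrict W$ belongs to $\A_m\cap N$ and meets the
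same requirement, and $\delta\in G_1(T\restrict W)$ by \eqref{eq:restrict}. So
$\A_m$ is $1$-abundant, and $\A_{m+1}$ is abundant by Lemma \ref{lem:step}.
Again every $\A_m$ is non-empty, and the theorem is proved.
\end{proof}

Theorem \ref{thm:main} settles the balanced relation on $\omega_2$ for two
colors. The proof of Theorem \ref{thm:positive} uses the fact that there are
only two colors, and it handles only trees of finite height. It therefore
leaves the following questions open.
\begin{prob}
Is $\omega_2\rightarrow(\omega_1^2+2)^2_3$ consistent?
\end{prob}
\begin{prob}
Is it consistent that $\omega_2\rightarrow(\omega_1^2+2,\alpha)^2$ for every
$\alpha<\omega_2$?
\end{prob}

\end{document}
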